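# Absence of ballistic behavior and diffusive bounds in smooth random potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Langevin equation in a smooth Gaussian random potential of fixed strength, for small or vanishing friction $\gamma$. In every dimension $d\ge2$ the Hamiltonian motion has zero asymptotic velocity, and the effective diffusion coefficient satisfies $\gamma D_\gamma\to0$. In the plane we prove that the Hamiltonian flow is recurrent and that the particle spreads at most diffusively, for all times. The diffusive bound persists under small friction on all time scales $o(1/\gamma)$. No weak coupling limit is taken and no hyperbolicity is used. The planar results follow from a one-sided Ohm's law, obtained by gluing pairs of trajectories behind unstable periodic orbits.

## 1 Introduction and Main Results

A particle that moves in a potential $V$ and is coupled to a heat bath at inverse temperature $\beta$ is described by the Langevin equation
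$$
\ddot q=-\nabla V(q)-\gamma\dot q+\sqrt{2\gamma\beta^{-1}}\,\xi(t),\qquad q\in\mathbb R^d, \tag{1.1}
$$
where $\xi$ is white noise. For fixed $\gamma>0$, and for periodic or stationary random $V$, the motion is diffusive at large scales, with a coefficient $D_\gamma\le(\beta\gamma)^{-1}$; see [PV]. The upper bound is the value for a free particle. The basic question is what happens when the bath is removed.

Hairer and Pavliotis [HP] answered it for periodic potentials in one dimension. There $\gamma q(t/\gamma)$ has a nontrivial limit, and $\gamma D_\gamma\to D^*>0$. The particle is thus ballistic up to times of order $1/\gamma$, and only the bath makes it diffuse. For numerical studies in two dimensions, see [PSV, SLL].

In a disordered medium of dimension $d\ge2$, the potential alone is expected to randomize the velocity. This has been proved in limits where the disorder becomes weak [KP, DGL, KR] or dilute [LT]. At fixed disorder, Knauf and Schumacher [KS] showed that asymptotic velocities exist. For smooth potentials we know of no earlier proof that they vanish. Recurrence in the plane was conjectured for random hard scatterers by Lenci [Le], and proved for such scatterers in tubes [CLS]; see also [CL]. Smooth potentials have the further difficulty that their phase space contains elliptic islands, so the theory of hyperbolic systems is not available.

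Throughout, $V$ is a centered stationary Gaussian field whose covariance $K$ satisfies:

**(A1)** $K$ is smooth, radial and compactly supported.

**(A2)** $\hat K(k)\ge c\exp(-|k|^\alpha)$ for some $c>0$ and $\alpha\in(0,1)$.

An example is $K=\int_0^1 (\kappa_r*\kappa_r)\, e^{-1/\sqrt r}\,dr$, where $\kappa_r=\kappa(\cdot/r)$ and $\kappa\ge0$ is a radial bump function. Adding an arbitrarily small multiple of it to any covariance satisfying (A1) gives another example.

We write $p=\dot q$ and $H=|p|^2/2+V(q)$. The law of $V$ is $\mathbf P$, with expectation $\mathbf E$. We denote by $\mathbb P$ the law of the process in equilibrium: $q(0)=0$, and $(V,p(0))$ has law $\pi\propto e^{-\beta H(0,p)}\,\mathbf P(dV)\,dp$. The effective diffusion coefficient is given by the Green–Kubo formula
$$
D_\gamma=\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda t}\,\mathbb E[p_1(0)p_1(t)]\,dt. \tag{1.2}
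$$
Our first result shows that disorder destroys the ballistic regime.

**Theorem 1.1.** *Let $d\ge2$. If $\gamma=0$, then $q(t)/t\to0$ almost surely. As $\gamma\to0$, one has $\gamma q(t/\gamma)\to0$ in $L^2(\mathbb P)$ for every $t$, and*
$$\lim_{\gamma\to0}\gamma D_\gamma=0.$$

Our main results concern the plane, where we reach the diffusive scale.

**Theorem 1.2.** *Let $d=2$. For every $E>0$ there are an open interval $I\ni E$ and constants $C,\gamma_0>0$ such that*
$$
\mathbb P\Big(\sup_{s\le t}|q(s)|\ge L,\ \ H\in I\text{ throughout }[0,t]\Big)\le \frac{Ct}{L^2} \tag{1.3}
$$
*for all $\gamma\in[0,\gamma_0]$ and all $t,L>0$. Moreover, without any restriction on the energy, the random variables*
$$t^{-1/2}\sup_{s\le t}|q(s)|$$
*are tight along every sequence of pairs $(\gamma,t)$ with $t\to\infty$ and $\gamma t\to0$. This includes the Hamiltonian case $\gamma=0$.*

**Theorem 1.3.** *Let $d=2$ and $\gamma=0$. For almost every $V$ the Hamiltonian flow is recurrent: almost every point of any measurable subset of $\mathbb R^4$ returns to that subset at arbitrarily large times.*

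**Remark 1.4.** For $\gamma=0$, integrating (1.3) and using $\mathbb E|q(t)|^4\le Ct^4$ gives $\mathbb E[|q(t)|^2;H\in I]\le Ct\log t$ for $t\ge2$ and every compact $I\subset(0,\infty)$. At negative energies all orbits are bounded.

**Remark 1.5.** We prove upper bounds only, and no central limit theorem at $\gamma=0$. We do not control $C$ as $E\to0$ or $E\to\infty$. In particular, the expected bound $\sup_\gamma D_\gamma<\infty$ remains open.

The main technical result is a one-sided Ohm's law. Fill phase space with independent particles of density $e^{-\beta H}$. Let $\mathcal J_I(a,b)$ be the mean number of passages per unit time from $|q|=a$ to $|q|=b$ during which the energy stays in $I$. The precise definition is in Section 4.

**Theorem 1.6.** *Let $d=2$. For every $E>0$ there are an open interval $I\ni E$ and constants $C,a_0,\gamma_0>0$ such that*
$$
\mathbf E\,\mathcal J_I(a,b)\le\frac{C}{\log(b/a)}\qquad\text{for all }\gamma\in[0,\gamma_0],\ a\ge a_0,\ b\ge4a.
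$$

The idea is as follows. Trajectories entering a region for the first time do not depend on the potential inside it. A small bump placed there can send one of them back along the time reversal of another. By the Cauchy–Schwarz inequality, an incoming flux $A$ then loses at least $cA^2$. Summing these losses gives an analogue of the Nash-Williams bound for electrical networks [NW].

The obstacle is that all first visits might merely graze the region, where no bump can act on them. We exclude this by building regions whose boundaries follow unstable periodic orbits. These are the dividing orbits of transition state theory [PP]. We find them as shortest paths for the Jacobi metric, in the tradition of Seifert [Se]. The proof of Theorem 1.1 uses a simpler local modification, in the spirit of [BK].

Section 2 treats the scaling $\gamma q(t/\gamma)$, and Section 3 the diffusion coefficient. In Section 4 we derive Theorems 1.2 and 1.3 from Theorem 1.6, which is proved in Section 5.

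## 2 Ballistic Scaling: the $d\ge2$ Case

Rescaling time and $V$, we may take $\beta=1$. Then (1.1) reads
$$
dq=p\,dt,\qquad dp=-\nabla V(q)\,dt-\gamma p\,dt+\sqrt{2\gamma}\,dw .
$$
Almost surely $V$ is smooth and $\nabla V$ grows at most linearly, so solutions are global. We write $z=(q,p)$ and $\bar z=(q,-p)$. For fixed $V$, the law of the solution started at $z$ is $P_z$, with expectation $E_z$. Open balls are denoted by $B(x,r)$, and $B_r=B(0,r)$.

The measure $\mu=e^{-H}dz$ is invariant and defines a two-sided stationary path measure $P_\mu$. We use detailed balance in the following standard form:

**(DB)** Under $P_\mu$, given $z_0=z$, the reversed past $(\bar z_{-t})_{t\ge0}$ has law $P_{\bar z}$ and is independent of the future.

The environment process $(V(q(t)+\cdot),p(t))$ is stationary under $\mathbb P$, with law $\pi$.

Fix $\alpha'\in(\alpha,1)$, and call $g\in C_c^\infty$ *admissible* if $|\hat g(k)|\le C\exp(-|k|^{\alpha'})$. By (A2), such a $g$ lies in the Cameron–Martin space, so $V+g$ and $V$ have equivalent laws. Gevrey bump functions provide admissible mollifiers of arbitrarily small support. We can therefore fix a countable family $\mathcal D=\{g_1,g_2,\dots\}$ of admissible functions with the following property: every $h\in C_c^\infty$ is a $C^3$ limit of elements of $\mathcal D$ supported in any prescribed neighborhood of $\operatorname{supp}h$.

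Let $R$ exceed the range of $K$, and put $\Sigma_x=\{q_1=x,\ p_1>0\}$. On $\Sigma_x$ we use the coordinates $(q_\perp,p_\perp,e)$, where $e$ is the energy. For $\gamma=0$ and $\zeta\in\Sigma_0$, let $\Pi(V,\zeta)$ be the point at which the trajectory meets $\Sigma_R$. It is defined whenever the trajectory gets there with $p_1>0$ all along.

**Lemma 2.1.** *Let $V$ be smooth, and let $\zeta\in\Sigma_0$ and $\zeta'\in\Sigma_R$ have the same energy $e$. There are a finite tuple $g$ of elements of $\mathcal D$ supported in $\{0<q_1<R\}$ and a parameter $\theta^*$ such that $\Pi(V+\theta^*\cdot g,\zeta)=\zeta'$. They can be chosen so that $\theta\mapsto\Pi(V+\theta\cdot g,\zeta)$ is a submersion into $\Sigma_R\cap\{H=e\}$ at $\theta^*$.*

*Proof.* Choose a smooth curve $c(t)$ with $\dot c_1>0$ which initially follows the trajectory leaving $\zeta$ and finally follows the trajectory arriving at $\zeta'$. Set
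$$
h(q)=e-\tfrac12|\dot c|^2-V(c)-\big(\ddot c_\perp+\nabla_\perp V(c)\big)\cdot(q_\perp-c_\perp),
$$
where $c$ is evaluated at the time when $c_1=q_1$. Cut $h$ off in $q_\perp$, away from the curve. It vanishes near $q_1=0$ and $q_1=R$.

The curve satisfies the transverse Newton equations for $V+h$ and has constant energy. Since $\dot c_1>0$, it is a trajectory.

The construction can be made smooth in the transverse coordinates of $\zeta'$. Let $h_1,\dots,h_{2d-2}$ be the derivatives of $h$ in these coordinates. Then $\theta\mapsto\Pi(V+h+\sum\theta_ih_i,\zeta)$ has derivative equal to the identity at $0$. By the inverse function theorem, $\zeta'$ is still attained at a regular point when $h$ and the $h_i$ are replaced by close elements of $\mathcal D$. ∎

**Proposition 2.2.** *If $d\ge2$ and $\gamma=0$, then $q(t)/t\to0$ almost surely and in $L^2(\mathbb P)$.*

*Proof.* By the ergodic theorem, the limits $v^\pm=\lim_{t\to\pm\infty}q(t)/t$ exist almost surely and in $L^2$, and they are equal. The exceptional set is invariant under the flow, so
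$$
v^+=v^-\quad\text{for almost every }(V,\zeta),\ \zeta\in\Sigma_0. \tag{2.1}
$$

Suppose that the set $S$ of energies $e$ with $\mathbb P(v^+\ne0\mid H=e)>0$ has positive measure. Take disjoint open cones $\Gamma,\Gamma'\subset\{v_1>0\}$. By isotropy, $v^+$ lies in each of them with positive probability at almost every energy in $S$.

Let $\mathcal A$ be the set of $(V,\zeta)$ with $\zeta\in\Sigma_0$ whose past stays in $\{q_1<0\}$ and has $v^-\in\Gamma$. Let $\mathcal A'$ be the set of $(V,\zeta')$ with $\zeta'\in\Sigma_R$ whose future stays in $\{q_1>R\}$ and has $v^+\in\Gamma'$.

By Sard's theorem, a trajectory with $v_1^\pm>0$ makes its first and last crossings of almost every hyperplane $\{q_1=x\}$ transversally. Hence it spends a positive amount of time at transversal first crossings, and likewise at transversal last crossings. By stationarity in time and space, $\mathcal A$ and $\mathcal A'$ both have positive measure at almost every energy in $S$.

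These two sets depend on independent parts of $V$. So the triples $(V,\zeta,\zeta')$ with $(V,\zeta)\in\mathcal A$, $(V,\zeta')\in\mathcal A'$ and equal energies have positive measure for
$$\mathbf P(dV)\,de\,dq_\perp dp_\perp\,dq'_\perp dp'_\perp.$$
Since $\mathcal D$ is countable, a single tuple $g$ works in Lemma 2.1 on a subset of positive measure.

Under a submersion, a subset of the image of positive measure has a preimage of positive measure. Thus the triples $(V,\zeta,\theta)$ with
$$(V,\zeta)\in\mathcal A,\qquad \big(V,\Pi(V+\theta\cdot g,\zeta)\big)\in\mathcal A'$$
have positive measure. For each of them, the trajectory through $\zeta$ in the potential $V+\theta\cdot g$ has $v^-\in\Gamma$ and $v^+\in\Gamma'$. Fix $\theta$ by Fubini's theorem. Since $V+\theta\cdot g$ and $V$ have equivalent laws, this contradicts (2.1). ∎

Let $\|\cdot\|$ be the $L^2$ norm, and let $q^0$ be the solution with $\gamma=0$. For fixed $T$ we have $q(T)\to q^0(T)$ as $\gamma\to0$. The convergence holds in $L^2$, because fourth moments are bounded. Stationarity gives $\|q(t)\|\le(t/T)\|q(T)\|+CT$. Hence
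$$
\limsup_{\gamma\to0}\|\gamma q(t/\gamma)\|\le t\,\inf_T\frac{\|q^0(T)\|}{T}=0. \tag{2.2}
$$

## 3 The Effective Diffusion Coefficient

We now show that $D_\gamma$ is controlled by the motion at times of order $1/\gamma$. Fix $\gamma>0$. Let $\mathcal L$ be the generator of the environment process on $L^2(\pi)$, and let $\mathcal R$ be the involution induced by $p\mapsto-p$. By (DB), $\mathcal L^*=\mathcal R\mathcal L\mathcal R$. Write $u^\pm=(u\pm\mathcal Ru)/2$.

**Lemma 3.1.** *For $u$ in the domain of $\mathcal L$, one has $\gamma\|u^-\|^2\le-\langle u,\mathcal Lu\rangle$.*

*Proof.* Let $\mathcal N=-\Delta_p+p\cdot\nabla_p$. Let $\varphi$ be a finite sum of products $\chi(V)h(p)$, where $h$ is a nonconstant Hermite polynomial and $\chi$ is a bounded function mollified over translations. By Itô's formula, $\varphi$ is in the domains of $\mathcal L$ and $\mathcal L^*$, and $(\mathcal L+\mathcal L^*)\varphi=-2\gamma\mathcal N\varphi$.

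The Cauchy–Schwarz inequality for the nonnegative quadratic form $-\langle\cdot,\mathcal L\cdot\rangle$ gives
$$
\gamma\langle u,\mathcal N\varphi\rangle^2\le-\langle u,\mathcal Lu\rangle\,\langle\varphi,\mathcal N\varphi\rangle\le-\langle u,\mathcal Lu\rangle\,\|\mathcal N\varphi\|^2 .
$$
Every function that is odd in $p$ is a limit of functions $\mathcal N\varphi$. ∎

**Proposition 3.2.** *The limit (1.2) exists, and*
$$
0\le\gamma D_\gamma\le\frac{\mathrm e}{2}\int_0^\infty e^{-t}\,\|\gamma q_1(t/\gamma)\|^2\,dt .
$$

*Proof.* Let $u=(\lambda-\mathcal L)^{-1}p_1$. The integral in (1.2) equals
$$
G(\lambda)=\langle p_1,u\rangle=\lambda\|u\|^2-\langle u,\mathcal Lu\rangle=\frac{\lambda^2}{2}\int_0^\infty e^{-\lambda t}\|q_1(t)\|^2dt .
$$
Since $(\lambda-\mathcal L^*)^{-1}p_1=-\mathcal Ru$, Lemma 3.1 gives
$$
G'(\lambda)=\langle\mathcal Ru,u\rangle\ge-\|u^-\|^2\ge-G(\lambda)/\gamma .
$$
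So $e^{\lambda/\gamma}G(\lambda)$ is nonnegative and nondecreasing. Therefore $G(0+)$ exists and is at most $\mathrm e\,G(\gamma)$. ∎

As $\|\gamma q_1(t/\gamma)\|\le t$, dominated convergence and (2.2) complete the proof of Theorem 1.1.

## 4 Diffusive Scaling: the $d=2$ Case

From now on $d=2$. We use one result from percolation theory. Muirhead, Rivera and Vanneuville [MRV] located the phase transition at level zero for smooth, nondegenerate, centered planar Gaussian fields with square symmetry and mild decay of correlations. Our fields satisfy these hypotheses. We need their result in the form
$$
\liminf_{R\to\infty}\mathbf P\big(\{V\ge E\}\text{ connects }B_R\text{ to }\partial B_{2R}\big)=0\qquad\text{for every }E>0. \tag{4.1}
$$
By finite range dependence and a Peierls argument, all components of $\{V\ge E\}$ are then bounded. By symmetry, so are those of $\{V\le-E\}$.

Fix $V$ and $a$. An *excursion* is the piece of a path over a connected component of $\{t:|q_t|>a\}$ with finite left endpoint. We measure time from that endpoint. For a set $\mathcal A$ of excursions, let $\mathbf N(\mathcal A)$ be the $P_\mu$-integral of the number of excursions in $\mathcal A$ that start during $[0,1]$. Stationarity gives Campbell's formula: for $G\ge0$,
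$$
\int\mathbf N(d\omega)\int_0^{\operatorname{duration}(\omega)}G(\omega,t)\,dt=\int G(\omega^0,t^0)\,dP_\mu . \tag{4.2}
$$
Here $\omega^0$ is the excursion in progress at time $0$ and $t^0$ is its age. The integrand is zero if there is no such excursion. In particular,
$$
\mathbf N(\text{reach }|q|=a+1)\le\int_{a\le|q|\le a+1}|p|\,d\mu, \tag{4.3}
$$
and for $a\ge1$ the right side has $L^2(\mathbf P)$ norm at most $Ca$.

We call an excursion *alive* as long as its energy has stayed in $I$, and we define
$$\mathcal J_I(a,b)=\mathbf N(\text{reach }|q|=b\text{ alive}).$$

*Proof of Theorem 1.2.* Let $L=5a$ with $a\ge a_0$. Consider a path that starts in $B_a$ and moves a distance $L$ by time $t$, with energy in $I$. It starts an excursion counted by $\mathcal J_I(a,4a)$ during $[0,t]$. Integrate with respect to $P_\mu$ and $\mathbf P$. By translation invariance, the probability in (1.3) is at most
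$$Ca^{-2}\,t\,\mathbf E\mathcal J_I(a,4a)\le Ct/L^2.$$
For $L<5a_0$, Markov's inequality for $\int_0^t|p|\,ds$ gives the bound $Ct/L\le C't/L^2$.

For tightness, note that $dH=\gamma(2-|p|^2)\,dt+\sqrt{2\gamma}\,p\cdot dw$. So the oscillation of $H$ on $[0,t]$ tends to $0$ in probability when $\gamma t\to0$. With probability close to one, the initial energy lies in $(-\infty,-2\varepsilon]\cup[\varepsilon,1/\varepsilon]$ for a small $\varepsilon$. In the first case the particle stays in a bounded component of $\{V\le-\varepsilon\}$. In the second case, cover $[\varepsilon,1/\varepsilon]$ by finitely many intervals $I$ and apply (1.3). ∎

*Proof of Theorem 1.3.* It suffices to show that every wandering set $A$ of the time-one map is null. On $\{H<0\}$ this follows from Poincaré's theorem. Countably many intervals $I$ cover $(0,\infty)$, so we may assume $A\subset\{|q|\le a,\ H\in I\}$ with $a\ge a_0$ an integer.

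The first $n$ images of $A$ are disjoint. A point in one of them either has $|q|\le b$, or has started an excursion counted by $\mathcal J_I(a,b)$ in the last $n$ units of time. Hence
$$
n\mu(A)\le\mu(|q|\le b)+n\,\mathcal J_I(a,b).
$$
Letting $n\to\infty$ gives $\mu(A)\le\mathcal J_I(a,b)$. By Theorem 1.6, the right side almost surely decreases to $0$ as $b\to\infty$. ∎

## 5 Flux Bounds

In this section we fix $E>0$ and prove Theorem 1.6.

### 5.1 Barriers

For a function $F(q)$, its derivatives along the Hamiltonian flow are
$$\dot F=\nabla F\cdot p,\qquad \ddot F=\nabla^2F(p,p)-\nabla F\cdot\nabla V.$$
A *barrier at scale $\ell$* is a smooth function $F$ such that $F>0$ on $\bar B_\ell$, $F=-1$ outside $B_{5\ell}$, and
$$
H=E,\quad F=0,\quad\dot F=0\quad\Longrightarrow\quad\ddot F>0. \tag{5.1}
$$
Thus a trajectory of energy $E$ that arrives at $\{F\ge0\}$ must penetrate it.

**Proposition 5.1.** *The probability that $V$ has a barrier at scale $\ell$ tends to one as $\ell\to\infty$.*

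We use the Jacobi pseudo-distance
$$
\varrho(x,y)=\inf\int\sqrt{2(E-V)_+}\;|dq|,
$$
where the infimum is over piecewise smooth paths from $x$ to $y$. The first step is a standard shape theorem; compare [LW].

**Lemma 5.2.** *Almost surely $\varrho(0,x)\to\infty$ as $|x|\to\infty$. There is $m_0>0$ such that*
$$R^{-1}\sup_{x,y\in \bar B_R}\big|\varrho(x,y)-m_0|x-y|\big|\to0\quad\text{in probability as }R\to\infty.$$

*Proof.* Apply (4.1) at level $E/2$. For a suitable large $R$ and small $c>0$, every path from $B_{R-1}$ to $\partial B_{2R+1}$ has Jacobi length at least $c$, with probability as close to one as we wish. Finite range dependence and a Peierls argument give $\liminf\varrho(0,x)/|x|>0$. By the subadditive ergodic theorem and isotropy, $\varrho(0,x)/|x|$ converges in probability to a constant $m_0>0$.

The suprema of $\sqrt{2(E-V)_+}$ over unit squares have exponential moments and finite range dependence. Summing them along rows and columns gives a constant $C$ with the following property. For each $\varepsilon>0$, with probability tending to one, $\varrho(x,y)\le C\varepsilon R$ for all $x,y\in\bar B_R$ with $|x-y|\le\varepsilon R$. It now suffices to apply the pointwise limit to a finite $\varepsilon R$-net. ∎

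Almost surely $E$ is a regular value of $V$, since $(V,\nabla V)(x)$ has a bounded density. The components of $\{V\ge E\}$ then form a locally finite family of compact smooth domains, which we call *hills*. Collapsing each hill to a point turns $(\mathbb R^2,\varrho)$ into a proper length space, so shortest paths exist.

A shortest path between two hills visits finitely many hills. Between consecutive ones it is a trajectory of energy $E$, by Maupertuis' principle. As this trajectory approaches a hill, we have $p\to0$ and $\ddot V\le-c<0$. So it reaches the hill in finite time and comes to rest there.

We call such a piece a *gate*. It is half of a periodic orbit, of period $2\tau$ say. Near a turning point the position is an even function of time, hence a smooth function of $t^2$. A gate is therefore a smooth embedded arc that meets $\{V=E\}$ orthogonally.

Let $p(t;x)$ be the momentum at time $t$ of the trajectory released from rest at $x$. A gate gives a zero $(x,\tau)$ of
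$$
\Xi(x,t)=\big(V(x)-E,\ p(t;x)\big)\in\mathbb R^3 .
$$

**Lemma 5.3.** *Almost surely, $D\Xi$ is invertible at every gate.*

*Proof.* Fix $g\in\mathcal D$, and let $\Xi(x,t,\theta)$ be the map associated with $V+\theta g$. Let $\mathcal B_g$ be the set of potentials for which there is a zero $(x,t,0)$ where $D_{(x,t,\theta)}\Xi$ is onto but $D_{(x,t)}\Xi$ is singular. By Sard's theorem, $\mathcal B_g$ meets every line $V+\mathbb Rg$ in a null set. Fubini's theorem and the equivalence of laws give $\mathbf P(\mathcal B_g)=0$.

It remains to find, for each gate, some $g\in\mathcal D$ that makes $D_{(x,t,\theta)}\Xi$ onto. Varying $x$ changes the first component. Varying $t$ changes $p$ along $\nabla V(q(\tau))$. Let $\nu$ be the unit normal to the gate at $q(\tau)$, and solve $\ddot Y=-\nabla^2V\,Y$ with $Y(\tau)=\nu$ and $\dot Y(\tau)=0$. Then
$$
\nu\cdot\partial_\theta p(\tau;x)=-\int_0^\tau\nabla g(q(t))\cdot Y(t)\,dt .
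$$
For $t$ near $\tau$, the vector $Y(t)$ is transverse to the gate. Take $g$ vanishing on the gate, with normal derivative a bump near such a point $q(t)$, $t<\tau$. The integral is then nonzero, so the derivative is onto. This persists for nearby elements of $\mathcal D$. ∎

**Lemma 5.4.** *Almost surely, near every gate there is a smooth function $f$, vanishing on the gate and with $\nabla f\neq0$, such that $f-\varepsilon$ and $-f-\varepsilon$ satisfy (5.1) for all small $\varepsilon>0$.*

*Proof.* Choose coordinates $(s,y)$ near the gate with the following properties. The gate is $\{y=0,\ 0\le s\le S\}$. On it, $s$ is arc length and $\partial_y$ is the unit normal. The set $\{V=E\}$ is $\{s=0\}\cup\{s=S\}$.

Let $v(s)=\sqrt{2(E-V(s,0))}$. The ratio $2(E-V)/v^2$ is smooth and positive. So the graph $y=\varepsilon\varphi(s)$ has Jacobi length $\int_0^Sv\,\Lambda(s,\varepsilon\varphi,\varepsilon\varphi')\,ds$ with $\Lambda$ smooth. Its second derivative at $\varepsilon=0$ has the form
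$$
\int_0^Sv\,\big(\varphi'^2+2b_1\varphi\varphi'+b_2\varphi^2\big)\,ds=\int_0^\tau(\dot\varphi^2-Q\varphi^2)\,dt. \tag{5.2}
$$
Here $dt=ds/v$, and $Q=\frac12(v^2)'b_1+v^2(b_1'-b_2)$ is smooth in $s$. The integration by parts has no boundary terms because $v$ vanishes at both ends.

By Maupertuis' principle, the $y$-component of any solution of the linearized flow tangent to $\{H=E\}$ solves the Jacobi equation
$$\ddot y+Qy=0.$$
This holds between turning times, and at them by continuity.

Let $\lambda$ be the lowest eigenvalue of $-\partial_t^2-Q$ on $2\tau$-periodic functions, with eigenfunction $\varphi>0$. By uniqueness, $\varphi$ is even about $0$ and $\tau$, so it is a smooth function of $s$. The gate minimizes length between two hills, so (5.2) gives $\lambda\ge0$.

Suppose that $\lambda=0$. Move the point of release along $\{V=E\}$. The resulting variation has $\dot y(0)=0$, so its $y$-component is a multiple of $\varphi$, and $\dot y(\tau)=0$. The variation of $p(\tau)$ is then parallel to $\nabla V$, and it can be cancelled by varying $t$. This contradicts Lemma 5.3. Hence $\lambda>0$.

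Extend $\varphi(s)$ smoothly beyond $[0,S]$, and put $f=y/\varphi(s)$. On the energy surface near the gate, the equations $f=\dot f=0$ define exactly the periodic orbit. Their differentials are independent along it, including at the turning points, where $(y,p)$ are coordinates on the energy surface. The Jacobi equation gives $\frac{d}{dt}(\varphi^2\dot f)=\lambda\varphi^2f$ to first order. Therefore
$$\ddot f=\lambda f+O(f^2)\qquad\text{when }H=E\text{ and }\dot f=0.\qquad∎$$

*Proof of Proposition 5.1.* Take an equilateral triangle centered at $0$, with inradius $2\ell$ and circumradius $4\ell$. With probability tending to one, there is a hill within $\sqrt\ell$ of each vertex. Join these three hills by shortest paths. By Lemma 5.2, with probability tending to one each path, together with the hills it visits, stays within $\ell/2$ of the corresponding side.

Any two gates on these paths are equal or disjoint. Indeed, they lie on shortest paths issuing from a common hill. If they meet at a point where $V<E$, switching from one path to the other there gives another shortest path. That path is smooth, so the gates are tangent and hence equal. If they share an endpoint, they are equal by uniqueness for Newton's equation.

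Replace each gate by the closed strip $\{|f|\le\varepsilon\}$ from Lemma 5.4, prolonged slightly into $\{V>E\}$ at both ends. For small $\varepsilon$, distinct strips are disjoint. Connect consecutive strips by paths in the interiors of the hills. The resulting compact set contains a loop that winds once around $\bar B_\ell$.

Let $\Omega$ be the component of its complement containing $\bar B_\ell$. Then $\bar\Omega\subset B_{5\ell}$. Near each point of $\partial\Omega\cap\{V\le E\}$, the set $\Omega$ is given by $\pm f-\varepsilon>0$. Use a partition of unity to patch these local functions with

- the constant $1$ on $\Omega$,
- the constant $-1$ outside $\bar\Omega$,
- the constant $0$ on $\{V>E\}\cap(B_{5\ell}\setminus\bar B_\ell)$.

Near each of its zeros in $\{V\le E\}$, the patched function equals $\pm f-\varepsilon$. It is therefore a barrier. ∎

### 5.2 Mirrors

The next lemma says that a small wall with random tilt and position returns any incoming family of trajectories partly onto its own time reversal.

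Fix $v>0$. Let $u$ be smooth, with $u=0$ on $(-\infty,-\frac12]$, $u'>0$ on $(-\frac12,0]$ and $u(0)>v^2/2$. Choose $h_0^*,h_1^*,h_2^*\in C_c^\infty(B_1)$ which, near the segment $[-1,0]\times\{0\}$, are given by
$$
h_0^*=u(q_1),\qquad h_1^*=q_2\,u'(q_1),\qquad h_2^*=-u'(q_1).
$$

**Lemma 5.5.** *There are a neighborhood $N$ of $((-3,0),(v,0))$ and constants $c,T>0$ with the following property. Suppose that $\gamma\ge0$ is small enough and that the smooth functions $(W,h_0,h_1,h_2)$ are close enough to $(0,h_0^*,h_1^*,h_2^*)$ in $C^3(B_5)$, with each $h_j$ supported in $B_1$. Then for every bounded $\psi\ge0$ vanishing outside $N$,*
$$
\int_{|\theta|\le1}d\theta\int_0^Tdt\int dz\;\psi(z)\,E_z^\theta\big[\psi(\bar z_t);\mathcal T_t\big]\ge c\Big(\int\psi\,dz\Big)^2. \tag{5.3}
$$
*Here $E^\theta_z$ refers to the potential $W+h_0+\theta_1h_1+\theta_2h_2$, and $\mathcal T_t$ is the event that during $[0,t]$ the position stays in $B_5$ and visits $B_1$.*

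*Proof.* **Step 1: the return map.** Let $\gamma=0$. On $\Sigma_{-2}$ use the coordinates $\zeta=(y,\eta,e)=(q_2,p_2,H)$, near the base point $(0,0,v^2/2)$. For small $\theta$, follow the trajectory until it returns to $q_1=-2$, after a time $\tau$, and then reverse its momentum. This defines
$$s_\theta(y,\eta,e)=(y',\eta',e).$$
By reversibility, $s_\theta$ is an involution. As a function of $(\zeta,\theta)$ it depends continuously in $C^2$ on the data in $C^3$.

For the starred data and $\theta_1=0$, we have $(y',\eta')=(y+\tau\eta,-\eta)$. Put $r=\eta'-\eta$. Near the base point, for all nearby data, $\partial_yy'>0$ and $\partial_\eta r\ne0$.

If $r=0$, the increasing map $y\mapsto y'$ exchanges $y$ and $y'$, so $y'=y$. Using $r$ as a coordinate in place of $\eta$, we conclude that
$$m=(y'-y)/r$$
extends to a $C^1$ function, which depends continuously in $C^1$ on the data.

We compute at the base point for the starred data. To first order, $\theta_2$ translates the wall. So $\partial_{\theta_2}\tau=2/v$, which gives $\partial_{\theta_2}m=-1/v$, while $\partial_{\theta_2}r=0$. Moreover $\partial_{\theta_1}r=\int u'(q_1)\,dt=2v$. Hence $\theta\mapsto(r,m)$ is a local diffeomorphism.

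It follows that the image of Lebesgue measure on a small disc $\Theta$ about $0$ dominates $c\,dr\,dm$ on a fixed rectangle $(-r_0,r_0)\times M$. This is uniform over nearby data and over $\zeta$ in a small neighborhood $\Sigma^*$ of the base point. Take $\Sigma^*$ of diameter less than $r_0$. For $\Psi\ge0$ supported in $\Sigma^*$,
$$
\begin{aligned}
\int_\Theta d\theta\int\Psi(\zeta)\Psi(s_\theta\zeta)\,d\zeta
&\ge c\int_M dm\int d\zeta\int dr\;\Psi(y,\eta,e)\,\Psi(y+mr,\eta+r,e)\\
&=c\int_M dm\int dy\,de\Big(\int\Psi(y+m\eta,\eta,e)\,d\eta\Big)^2\\
&\ge c'\Big(\int\Psi\,d\zeta\Big)^2 .
\end{aligned}\tag{5.4}
$$

**Step 2: the case $\gamma=0$.** Let $\phi_t$ be the Hamiltonian flow. Let $t_*$ be the time at which the reference trajectory from $((-3,0),(v,0))$ returns to $q_1=-3$, and put $t_\pm=t_*\pm\frac1{2v}$.

Choose $\Theta$ and a neighborhood $N'$ of this initial state small. Then all trajectories from $N'$ stay in $B_4$ up to time $t_+$ and visit $B_{1/2}$ before time $t_-$. Every point of $N'$ can be written as $x=\phi_{-s}\zeta$, with $\zeta\in\Sigma^*$ and $s$ near $1/v$. We have $dx=ds\,d\zeta$, and these coordinates do not depend on $\theta$.

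For $t=s+\tau+s'$, one has $\overline{\phi_tx}=\phi_{-s'}s_\theta\zeta$. Applying (5.4) to $\Psi(\zeta)=\int\psi(\phi_{-s}\zeta)\,ds$ gives
$$
\int_\Theta d\theta\int_{t_-}^{t_+}dt\int\psi(x)\,\psi(\overline{\phi_tx})\,dx\ge c\Big(\int\psi\Big)^2 \tag{5.5}
$$
for $\psi\ge0$ vanishing outside $N'$. Take $T=t_+$ and $N$ with closure in $N'$.

**Step 3: the case $\gamma>0$.** Let $x\in N'$, $\theta\in\Theta$, $t\in[t_-,t_+]$ and $|z-x|\le\sqrt\gamma$. We claim that
$$
P^\theta_z(z_t\in dz',\ \mathcal T_t)\ge c\gamma^{-2}\,dz'\qquad\text{on }|z'-\phi_tx|\le\sqrt\gamma. \tag{5.6}
$$
This is a simple case of the type of density bound found in [DM], and we give the proof.

Write $\phi_sx=(q^0_s,p^0_s)$ and $(\tilde q,\tilde p)=\gamma^{-1/2}(z_s-\phi_sx)$. With $W_\theta$ the full potential,
$$
d\tilde q=\tilde p\,ds,\qquad d\tilde p=(b-\gamma\tilde p)\,ds+\sqrt2\,dw,
$$
where
$$
b=-\gamma^{-1/2}\big(\nabla W_\theta(q^0+\sqrt\gamma\,\tilde q)-\nabla W_\theta(q^0)\big)-\sqrt\gamma\,p^0 .
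$$
If the drift of $\tilde p$ is removed, the process is Gaussian and nondegenerate at time $t$. For a large fixed $R$, its endpoint then has density at least $c$ on the unit ball, even on the event $\sup_s|(\tilde q,\tilde p)|\le R$.

On that event $b$ and $\dot b$ are bounded uniformly in $\gamma$, by the $C^3$ bound on $W_\theta$. Integrate $\int b\cdot d\tilde p$ by parts and apply Itô's formula to $\int\tilde p\cdot d\tilde p$. This bounds the Girsanov density from below by a positive constant. The event implies $\mathcal T_t$ once $R\sqrt\gamma<\frac12$, which proves (5.6).

Let $\chi_\gamma$ be the normalized indicator of the ball of radius $\sqrt\gamma$ in $\mathbb R^4$. By (5.6),
$$
P_z^\theta(\bar z_t\in dz',\ \mathcal T_t)\ge c\Big(\int_{N'}\chi_\gamma(z-x)\,\chi_\gamma(z'-\overline{\phi_tx})\,dx\Big)\,dz' .
$$
So (5.3) follows from (5.5) applied to $\psi*\chi_\gamma$. ∎

We now place finitely many mirrors behind a barrier.

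**Proposition 5.6.** *Let $W$ be a smooth potential with a barrier $F$, and let $Z=\{F\ge0\}$. Let $\mathcal Z$ be the union of the zero sets of $F$ and of finitely many other smooth functions satisfying (5.1). For all large $n$, and then all small $\delta>0$, the following holds, where $Z^+$ is the closed $1/n$-neighborhood of $Z$.*

*There are at most $n$ mirrors. Each consists of open sets $O,N\subset\mathbb R^4$, a closed disc $B\subset Z$ with $\operatorname{dist}(B,\mathcal Z)>1/n$, and three distinct functions $h_0,h_1,h_2\in\{g_1,\dots,g_n\}$ supported in $B$. Whenever $\gamma\le\delta$ and $\tilde W$ is smooth with $\|\tilde W-W\|_{C^3(Z^+)}\le\delta$, they have these properties.*

*(a) Every entrance state lies in the set $O$ of some mirror. Here an entrance state is one with $F=0$, $\dot F\ge0$ and $\big||p|^2/2+\tilde W(q)-E\big|\le\delta$.*

*(b) Started from an entrance state in $O$, the process in the potential $\tilde W$ spends expected time at least $\delta$ in $N$ before it hits $B$ or leaves $Z^+$.*

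*(c) For the potentials $\tilde W+h_0+\theta_1h_1+\theta_2h_2$ and every bounded $\psi\ge0$ vanishing outside $N$,*
$$
\int_{|\theta|\le1}d\theta\int_0^1dt\int\mu(dz)\,\psi(z)\,E_z^\theta\big[\psi(\bar z_t);\mathcal T_t\big]\ge\delta\Big(\int\psi\,d\mu\Big)^2 .
$$
*Here $\mathcal T_t$ is the event that during $[0,t]$ the position stays in $Z$ and visits $B$.*

*Proof.* For the potential $W$, the set $\mathcal K=\{H=E,\ F=0,\ \dot F\ge0\}$ is compact. By (5.1), there is $t_0>0$ such that every Hamiltonian trajectory from $\mathcal K$ has $\dot F>0$ on $(0,t_0]$.

Fix one such trajectory. Again by (5.1), it meets $\mathcal Z$ only at isolated times. Choose $t_1\in(0,t_0)$ with $q(t_1)\notin\mathcal Z$, and put $v=|p(t_1)|>0$.

Center space at $q(t_1)$, rotate $p(t_1)$ to $(v,0)$, and magnify space and time by $1/\varepsilon$. The friction becomes $\varepsilon\gamma$. Up to a constant, the rescaled potential tends to $0$ in $C^3(B_5)$ as $\varepsilon\to0$. For small fixed $\varepsilon$, Lemma 5.5 therefore gives (c), with $B=\bar B(q(t_1),\varepsilon)$ and $h_j\in\mathcal D$. We use here that on $N$ the measure $\mu$ is independent of $\theta$ and comparable to Lebesgue measure.

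The curve $q(t)$ is injective on $[0,t_0]$, because $F$ increases along it. So for small $\varepsilon$ the trajectory passes through $N$ before touching $B$. The same holds, with uniform margins, for initial states in a neighborhood $O$ of its starting point.

Cover $\mathcal K$ by finitely many such sets $O$, and then take $n$ large. As $\delta\to0$, the entrance states approach $\mathcal K$, which gives (a). The process from an entrance state is then uniformly close in probability, on $[0,t_0]$, to a trajectory from $\mathcal K$. Such a trajectory stays in $Z$, and (b) follows. ∎

### 5.3 Resampling the potential

Condition (5.1) is open in $F$ for the $C^2$ topology. So for each $\ell$ there is a countable list of functions that contains a barrier whenever one exists. For $x\in\ell\mathbb Z^2$, let $F_x$ be the first function on the list whose translate to $x$ is a barrier, if there is one. We regard $F_x$ as centered at $x$.

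Let $\mathcal Z$ be the union of all the zero sets of the $F_x$. Call $x$ *regular* if $F_x$ exists and the conclusion of Proposition 5.6 holds with parameters $(n,\delta)$, after translation to $x$. This depends only on the potential in $B(x,20\ell)$.

To make regularity a Borel event, we require it to hold also for all sufficiently $C^3$-close potentials with the same selected barriers. This costs at most halving $\delta$.

Let $\varepsilon_0$ be a small absolute constant. By Propositions 5.1 and 5.6, we can choose $\ell$, then $n$, then $\delta$, so that a site is regular with probability at least $1-\varepsilon_0$. We take $\ell$ larger than $2$ and than the range of $K$. Set
$$I=(E-\delta,E+\delta),\qquad\gamma_0=\delta.$$

Let $(f_i)$ be the family of translates, by $\ell\mathbb Z^2$, of those among $g_1,\dots,g_n$ that are supported in $B_{5\ell}$. For a test function $\varphi$, Sobolev embedding and (A2) give
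$$
\sum_i\langle\varphi,f_i\rangle^2\le C\sum_{j\le n}\|\varphi*g_j(-\,\cdot)\|_{H^2}^2\le C\int|\hat\varphi|^2\hat K .
$$
So for small $\sigma>0$, the kernel $K(x-y)-\sigma^2\sum_if_i(x)f_i(y)$ is the covariance of a smooth Gaussian field $U$. Take standard Gaussians $X_i,X_i'$, independent of each other and of $U$, and write
$$
V=U+\sigma\sum_iX_if_i,\qquad V'=U+\sigma\sum_iX_i'f_i .
$$
Both fields have law $\mathbf P$. **The particle moves in $V$, but barriers, regularity and mirrors are defined from $V'$.** They are therefore independent of the $X_i$.

Let $D_i$ be the convex hull of $\operatorname{supp}f_i$. Call $i$ *frozen* if $\operatorname{dist}(D_i,\mathcal Z)\le1/n$. Let $\mathcal G$ be the $\sigma$-field generated by $U$, all the $X_i'$, and the frozen $X_i$. Given $\mathcal G$, the other $X_i$ are independent standard Gaussians.

Call $x$ *good* if it is regular and
$$
\sigma\sum_{i:\,D_i\cap B(x,6\ell)\ne\emptyset}\big(|X_i'|+\mathbf 1_{\{i\text{ frozen}\}}|X_i|\big)\,\|f_i\|_{C^3}\le\delta/2. \tag{5.7}
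$$
Otherwise call it *bad*. Goodness is $\mathcal G$-measurable. Fix $\sigma$ so small that (5.7), even with the indicator removed, fails with probability at most $\varepsilon_0$.

The bad sites are thus contained in the union of two site percolations of density at most $\varepsilon_0$. Their ranges of dependence, in lattice units, are bounded by an absolute constant. For small $\varepsilon_0$, a Peierls argument shows that the connected clusters of bad cells $x+[-\ell/2,\ell/2]^2$ have diameters with exponential tails.

For good $x$, we call $Z_x=\{F_x\ge0\}$ a *chamber*. It contains the cell of $x$. For any site $x$, let $\Delta_x$ be $5\ell$ plus the largest distance from $x$ to a point of $\bar B(x,5\ell)$ or of a bad cluster meeting that ball. Then
$$
\mathbf P(\Delta_x>r)\le Ce^{-cr}. \tag{5.8}
$$
From now on, constants may depend on $E,\ell,n,\delta,\sigma$, but not on $a$, $b$ or $\gamma\le\gamma_0$.

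### 5.4 The gluing inequality

Let $a\ge a_0=100\ell$ and $a'=a+7\ell$. List the good sites with $|x|\ge a'$ as $x_1,x_2,\dots$, in order of nondecreasing $r_k=|x_k|$. Denote their chambers by $Z_1,Z_2,\dots$.

The *height* of an excursion is the supremum of the indices $k$ such that it visits $Z_k$ alive. It has a *record at $k$* if it hits $Z_k$ alive, strictly before hitting any $Z_j$ with $j>k$. Set
$$
J_k=\mathbf E\big[\mathbf N(\text{height}\ge k)\mid\mathcal G\big],\qquad A_k=\mathbf E\big[\mathbf N(\text{record at }k)\mid\mathcal G\big].
$$
These are finite by (4.3). Let $\mathcal S(k)=\{j\ge k:\ |x_j-x_k|\le11\ell\}$.

**Proposition 5.7.** *There is a deterministic $c>0$ such that, for every $k$,*
$$
\sum_{j\in\mathcal S(k)}(J_j-J_{j+1})\ge cA_k^2 .
$$

*Proof.* Call $i$ *inner* if it is not frozen and $D_i\subset Z_k$. The number of inner indices is bounded. Since $D_i$ is connected, every $i$ with $D_i\cap Z_k^+\ne\emptyset$ is frozen or inner. Let $\mathcal G_k$ be generated by $\mathcal G$ and all the coefficients that are not inner.

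The measure on excursions stopped on hitting $Z_k$ does not depend on the inner coefficients. To see this, let $T_k$ be the hitting time and use (4.2) with the weight $\mathbf 1_{\{t<T_k\}}/T_k$. The right side then involves only the potential outside the interior of $Z_k$.

Thus $A=\mathbf N(\text{record at }k)$ is $\mathcal G_k$-measurable, and so is the corresponding measure on the states at time $T_k$. By (5.7), these are entrance states in the sense of Proposition 5.6, with $W=V'$. By (a), some mirror receives mass at least $A/n$ in its set $O$. Fix that mirror.

The coefficients of its functions $h_0,h_1,h_2$ are inner. Let $\theta_1,\theta_2$ be the values of $\sigma X_i$ for $h_1,h_2$, and write
$$V=\tilde W+h_0+\theta_1h_1+\theta_2h_2 .$$
With conditional probability at least $c$, the value of $\sigma X_i$ for $h_0$ is so close to $1$, and the remaining inner ones are so close to $0$, that $\|\tilde W-V'\|_{C^3(Z_k^+)}\le\delta$. Fix such values. Independently of them, $\theta$ has density at least $c$ on the unit disc.

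Call an initial segment of an excursion an *approach* if

- it has a record at $k$,
- after time $T_k$ it stays in $Z_k^+\setminus B$,
- it ends in $N$.

An approach never touches $B$. Let $\psi(z)$ be the $P_{\bar z}$-probability that the path hits $\bar B_a$ and that its time reversal, from this hitting time, is an approach. Then $\psi$ does not depend on $\theta$. By (DB), (4.2), the strong Markov property at $T_k$, and (b),
$$
\int\psi\,d\mu\ge\delta A/n. \tag{5.9}
$$

Now fix $\theta$ and $t\le1$. By (DB) and the Markov property,
$$
\int\mu(dz)\,\psi(z)\,E_z^\theta\big[\psi(\bar z_t);\mathcal T_t\big] \tag{5.10}
$$
is the $P_\mu$-measure of the following event. The excursion in progress is an approach up to time $0$. During $[0,t]$ it stays in $Z_k$ and visits $B$. After time $t$ it returns to $\bar B_a$ along a reversed approach.

Such an excursion visits $Z_k$ alive, and every $Z_j$ with $j>k$ that it visits meets $Z_k^+$. So its height lies in $\mathcal S(k)$, whether or not it stays alive to the end. Moreover, its first visit to $B$ occurs during $[0,1]$. This confines its age at time $0$ to an interval of length one. By (4.2), the quantity (5.10) is therefore at most $\mathbf N(\text{height}\in\mathcal S(k))$.

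Integrate over $t$ and $\theta$, and use (c) and (5.9). We obtain
$$
\mathbf E\big[\mathbf N(\text{height}\in\mathcal S(k))\mid\mathcal G_k\big]\ge cA^2 .
$$
Jensen's inequality, conditionally on $\mathcal G$, completes the proof. ∎

### 5.5 Summing the losses

*Proof of Theorem 1.6.* For $r\ge a'$, let $J(r)=J_k$, where $k$ is the first index with $r_k\ge r$.

Consider an excursion counted by $J(r)$. Let $Z_k$ be the first chamber with $r_k\ge r$ that it hits, taking the largest index in case of a tie. The excursion has a record at $k$.

Before that time it has visited only chambers whose centers have norm less than $r$. Between its last such visit, or its start, and its arrival at $Z_k$, it moves in bad cells. Hence $r_k-\Delta_{x_k}\le r$, and
$$
J(r)\le\sum_kA_k\,\mathbf 1\{r_k-\Delta_{x_k}\le r\le r_k\}. \tag{5.11}
$$

Put $R=b/2$, and suppose that $J(R)>0$. Define
$$
G_k=\int_{[r_k-\Delta_{x_k},\,r_k]\cap[a',R]}\frac{dr}{r},\qquad\varphi(s)=\frac1{\max(s,J(R))^2}.
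$$
Divide (5.11) by $rJ(r)$ and integrate over $[a',R]$. For $r\le\min(r_k,R)$ we have $J(r)\ge\max(J_k,J(R))$. So the Cauchy–Schwarz inequality gives
$$
\log^2(R/a')\le\Big(\sum_kG_k^2\Big)\Big(\sum_kA_k^2\,\varphi(J_k)\Big).
$$

The function $\varphi$ is nonincreasing, and $J_j\le J_k$ for $j\in\mathcal S(k)$. Each $j$ belongs to boundedly many sets $\mathcal S(k)$. Proposition 5.7 therefore yields
$$
\sum_kA_k^2\,\varphi(J_k)\le C\sum_j(J_j-J_{j+1})\,\varphi(J_j)\le C\int_0^\infty\varphi(s)\,ds=\frac{2C}{J(R)} .
$$
Consequently
$$
J(R)\le\frac{C\sum_kG_k^2}{\log^2(R/a')},
$$
which also holds when $J(R)=0$.

If $\Delta_{x_k}\le r_k/2$, then $G_k\le2\Delta_{x_k}/r_k$, and $G_k=0$ unless $r_k\le2R$. In every case $G_k\le\log r_k$. Summing over lattice sites and using (5.8), we get $\mathbf E\sum_kG_k^2\le C\log(b/a)$. Since $b\ge4a$, we also have $\log(R/a')\ge c\log(b/a)$. Hence
$$\mathbf EJ(R)\le \frac C{\log(b/a)}.$$

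Finally, by (5.8), outside an event of probability at most $Ce^{-cb}$, every site $x$ whose cell meets $\partial B_b$ has $\Delta_x\le b/4$. In that case, every excursion that reaches $\partial B_b$ alive has visited, alive, a chamber with $r_k\ge R$. On the exceptional event we use (4.3) and the Cauchy–Schwarz inequality. Altogether,
$$
\mathbf E\,\mathcal J_I(a,b)\le\mathbf EJ(R)+Ca\,e^{-cb/2}\le\frac{C}{\log(b/a)}.\qquad∎
$$
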